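\documentclass[10pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[colorlinks,citecolor=black,linkcolor=black,urlcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}

\title[Degeneration and vanishing for semistable reduction]{Hodge degeneration and Kodaira vanishing for semistable reduction over the Witt vectors}
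\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every prime $p$, we construct a projective semistable surface over $W(k)$ whose special fiber carries a non-closed logarithmic $1$-form. Thus the logarithmic Hodge-to-de Rham spectral sequence need not degenerate, however large $p$ is compared with the dimension. The construction uses the Oort--Tate group scheme over the base $ab=p$, together with its grading. It also gives semistable threefolds violating Kodaira vanishing. We show that Kodaira vanishing does hold for semistable surfaces, and we determine all bidegrees below the dimension in which degeneration and vanishing survive.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $W=W(k)$. For a smooth projective $W$-scheme of relative dimension $n\le p$, Deligne and Illusie \cite{DI87} decomposed the de Rham complex of the special fiber. They deduced Hodge-to-de Rham degeneration and Kodaira--Akizuki--Nakano vanishing. Illusie asked whether the decomposition extends to semistable reduction \cite[Problem~7.14]{Ill02}, and Sheng and Shentu showed that it does not \cite{SS17,SS20}. However, they also proved that degeneration still holds for their examples when $n\le p$. To our knowledge it has remained open whether the two cohomological statements extend to semistable reduction over $W$ (for degeneration, see \cite[Problem~1.1]{SS20}). This paper settles both, in the following setting.

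\begin{definition}\label{def:ss}
By a \emph{semistable $W$-scheme of relative dimension $n$} we mean a regular scheme $X$, projective and flat over $W$ of pure relative dimension $n$, whose special fiber $Y$ is a reduced divisor with simple normal crossings.
\end{definition}

\begin{definition}\label{def:log}
The \emph{logarithmic de Rham complex} of $Y$ is $\omega^\bullet_Y:=\Omega^\bullet_{X/W}(\log Y)\otimes_Wk$. Its \emph{Hodge spectral sequence} is
\[
E_1^{j,i}=H^i(Y,\omega_Y^j)\Longrightarrow H^{i+j}(Y,\omega_Y^\bullet).
\]
\end{definition}

Both statements fail, in dimensions that do not depend on $p$.

\begin{theorem}\label{main1}
For every prime $p$ and every $n\ge2$, there are a semistable $W$-scheme $X$ of relative dimension $n$, whose special fiber $Y$ is connected with two components, and an ample line bundle $L$ on $X$ such that:
\begin{enumerate}
\item the map $d\colon H^0(Y,\omega^1_Y)\to H^0(Y,\omega^2_Y)$ is nonzero, so the Hodge spectral sequence does not degenerate at $E_1$;
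\item $H^0(Y,\omega^1_Y\otimes L^{-1})\ne0$ and $H^2(Y,L^{-1})\neq0$.
\end{enumerate}
\end{theorem}

The examples are of Godeaux--Serre type, except that the finite group scheme varies over $X$. We take the Oort--Tate group scheme $H$ of order $p$ over $W[a,b]/(ab-p)$. This base is itself semistable over $W$, and $H$ is graded, with $b$ in weight $p-1$. Along the component $a=0$ the group is infinitesimal, so an $H$-torsor determines a $1$-form, which has weight $-p$. Making this form vanish along the double locus $b=0$ uses up weight $p-1$. We arrange that the remaining weight is that of an ample line bundle. The table compares the outcome with the case of good reduction.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}
\hline
\textbf{Property of $Y$} & \textbf{$X$ smooth, $n\le p$} & \textbf{$X$ semistable, any $p$}\\
\hline
Decomposition in degrees $<p$ & holds & can fail for $n\ge2$ \cite{SS17}\\
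\hline
Degeneration at $E_1$ & holds & can fail for $n\geq2$\\
\hline
Akizuki--Nakano vanishing & holds & can fail for $n\geq2$\\
\hline
Kodaira vanishing & holds & holds for $n\le2$, can fail for $n\ge3$\\
\hline
\end{tabular}
\end{center}
\vspace{2mm}

The positive entry in the last column comes from our second theorem, which places no condition on $p$.

\begin{theorem}\label{main2}
Let $X$ be a semistable $W$-scheme of relative dimension $n\geq 1$.
\begin{enumerate}
\item The edge map $H^1(Y,\omega_Y^\bullet)\to H^1(Y,\cO_Y)$ is surjective.
\item If $n\ge2$, then $H^1(Y,L^{-1})=0$ for every ample line bundle $L$ on $Y$.
\end{enumerate}
\end{theorem}

Together, the two theorems decide every bidegree below the dimension.

\begin{corollary}\label{cor1}
Fix $p$ and integers $i,j\ge0$ and $n>i+j$. The following are equivalent.
\begin{enumerate}
\item For every semistable $W$-scheme $X$ of relative dimension $n$ and every ample line bundle $L$ on $X$, we have $H^i(Y,\omega_Y^j\otimes L^{-1})=0$.
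\item For every such $X$, all differentials with source $E_r^{j,i}$, $r\ge1$, vanish.
\item $j=0$ and $i\le1$.
\end{enumerate}
\end{corollary}

They also answer the corresponding question on the total space. Write $K_{X/W}=\Omega^n_{X/W}(\log Y)$.

\begin{corollary}\label{cor2}
If $X$ is a semistable $W$-scheme of relative dimension $2$ and $L$ is ample, then $H^i(X,K_{X/W}\otimes L)=0$ for $i>0$. In relative dimension $3$, for every $p$, there is a pair $(X,L)$ with $H^1(X,K_{X/W}\otimes L)\ne0$. For this pair, some section of $K_{X/W}\otimes L$ on $Y$ does not lift to $X$.
\end{corollary}

\begin{remark}\label{rmk:history}
For smooth schemes, degeneration is known to fail in dimension $p+1$ over $W$, by Petrov \cite{Pet23}, and in small dimension over ramified bases, by Lang \cite{Lan95} and Li \cite{Li22}. Li's construction is the closest to ours. He applies the method of Godeaux and Serre \cite{Ser58} to an Oort--Tate lift of $\alpha_p$ over a ramified quadratic extension of $\bZ_p$. In our construction the two factors of $p$ cut out the two components of $Y$, so no ramification is needed, and the grading survives.

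Failures of Kodaira vanishing in mixed characteristic are mentioned in the introduction of \cite{BMP23}; the point of Corollary~\ref{cor2} is the semistable model over $W$ and the sharp dimension. In the positive direction, Nakkajima and Yobuko \cite{NY19} obtain logarithmic degeneration and vanishing results for quasi-$F$-split special fibers. The Kodaira vanishing theorem of \cite{BBLSZ} for liftable local complete intersections applies in degrees below the codimension of the singular locus. It therefore does not reach $H^1$ when $Y$ is singular.
\end{remark}

\section{Preliminary reductions}

In this section and the next, $X$ is a semistable $W$-scheme of relative dimension $n\geq1$, the components of $Y$ are denoted by $Y_i$, and $F$ is the absolute Frobenius of $Y$. We write $h^i$ for $\dim_kH^i(Y,-)$.

\begin{remark}[Standard facts]\label{facts}
Near each closed point, $X$ is \'etale over $W[x_1,\dots,x_{n+1}]/(x_1\cdots x_r-p)$ for some $r\geq1$. In such a chart, $\Omega^1_{X/W}(\log Y)$ is generated by $\dlog x_1,\dots,\dlog x_r$ and $dx_{r+1},\dots,dx_{n+1}$, with the single relation $\sum_{l\le r}\dlog x_l=0$. We use the following facts.
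\begin{enumerate}
\item The sheaves $\omega^j_Y$ are locally free, and $\omega^n_Y$ is the dualizing sheaf of $Y$. There is a natural map of complexes $\Omega^\bullet_{Y/k}\to\omega_Y^\bullet$, which is an isomorphism on the smooth locus of $Y$.
\item There are Cartier isomorphisms $\omega_Y^j\simeq\cH^j(F_*\omega_Y^\bullet)$ of $\cO_Y$-modules \cite[Theorem~4.12(1)]{Kat89}.
\item If $\mathcal E$ is a vector bundle on $Y$ and $L$ is ample, then $H^i(Y,\mathcal E\otimes L^{-m})=0$ for $i<n$ and $m\gg0$. This follows from Serre duality and Serre vanishing.
\item The sequence $0\to\cO_Y\to\bigoplus_i\cO_{Y_i}\to\bigoplus_{i<j}\cO_{Y_i\cap Y_j}$ is exact.
\end{enumerate}
\end{remark}

We begin by reducing Theorem~\ref{main1} to the construction of ordinary $1$-forms on one component.

\begin{lemma}[Extension by zero]\label{extension}
Suppose that $Y=Y_1\cup Y_2$ and put $D=Y_1\cap Y_2$. There is an injection $\Omega^1_{Y_1}(-D)\to\omega^1_Y$ which is the identity over $Y_1\setminus D$.
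\end{lemma}

\begin{proof}
The kernel of $\Omega^1_{Y}|_{Y_1}\to\Omega^1_{Y_1}$ is generated by $dx_1$, where $x_1$ is a local equation of $Y_1$. Since $dx_1=x_1\dlog x_1$ vanishes in $\omega_Y^1|_{Y_1}$, we get a map $\Omega^1_{Y_1}\to\omega^1_Y|_{Y_1}$. It is an isomorphism away from $D$, hence injective. The ideal of $Y_2$ in $Y$ is $\cO_{Y_1}(-D)$, so $\omega^1_Y|_{Y_1}(-D)$ is a subsheaf of $\omega^1_Y$. Twisting the previous map by $\cO_{Y_1}(-D)$ proves the lemma.
\end{proof}

The next argument is Raynaud's descending induction \cite[Lemme~2.9]{DI87}, used here to produce a nonzero class.

\begin{proposition}\label{toH2}
Let $n\ge2$, and let $L_0$ be an ample line bundle on $Y$ with $H^0(Y,\omega^1_Y\otimes L_0^{-1})\ne0$. Then for some $e\ge0$ the line bundle $L=L_0^{p^e}$ satisfies $H^0(Y,\omega^1_Y\otimes L^{-1})\ne0$ and $H^2(Y,L^{-1})\ne0$.
\end{proposition}

\begin{proof}
By Remark~\ref{facts}(3), there is a largest $e\geq0$ such that $L=L_0^{p^e}$ has $h^1(L^{-1})+h^0(\omega^1_Y\otimes L^{-1})>0$. The complex $C=(F_*\omega_Y^\bullet)\otimes L^{-1}$ has terms $F_*(\omega^j_Y\otimes L^{-p})$. Hence $H^1(Y,C)=0$, by the maximality of $e$. The Cartier isomorphisms give an exact sequence
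\[
0\to H^1(Y,L^{-1})\to H^1(Y,C)\to H^0(Y,\omega^1_Y\otimes L^{-1})\to H^2(Y,L^{-1}).
\]
Thus $H^1(Y,L^{-1})=0$. It follows that $H^0(Y,\omega^1_Y\otimes L^{-1})$ is nonzero, and it injects into $H^2(Y,L^{-1})$.
\end{proof}

\begin{corollary}\label{criterion}
Let $n\geq2$, let $Y=Y_1\cup Y_2$ and $D=Y_1\cap Y_2$, and let $L_0$ be ample on $X$. Suppose that $\Omega^1_{Y_1}(-D)$ has a non-closed global section and that $H^0(Y_1,\Omega^1_{Y_1}(-D)\otimes L_0^{-1})\ne0$. Then $X$ and some positive power of $L_0$ satisfy (1) and (2) of Theorem~\ref{main1}.
\end{corollary}

\begin{proof}
Extend both sections to $Y$ by Lemma~\ref{extension}. The first remains non-closed, as one sees on the open set $Y_1\setminus D$. Apply Proposition~\ref{toH2} to the second.
\end{proof}

For Corollary~\ref{cor1} we also need the differential that is dual to the one in Theorem~\ref{main1}(1).

\begin{lemma}\label{dual}
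Suppose that $n=2$, that $Y$ is connected, and that $\eta\in H^0(Y,\omega^1_Y)$ is not closed. Then $d_1\colon H^2(Y,\cO_Y)\to H^2(Y,\omega^1_Y)$ is nonzero.
\end{lemma}

\begin{proof}
We first show that $d_1\colon H^2(Y,\omega^1_Y)\to H^2(Y,\omega^2_Y)$ is zero. Cohomology in degree $2$ commutes with reduction modulo $p$. So $H^2(X,K_{X/W})$ has one-dimensional reduction. It also has positive rank, hence is free of rank one. The map $H^2(X,\Omega^1_{X/W}(\log Y))\to H^2(X,K_{X/W})$ vanishes after inverting $p$, by Hodge theory. It is therefore zero, and so is its reduction.

By Serre duality there is a class $\alpha\in H^2(Y,\cO_Y)$ with $\alpha\cup d\eta\ne0$. Since $0=d_1(\alpha\cup\eta)=d_1\alpha\cup\eta\pm\alpha\cup d\eta$, we have $d_1\alpha\neq0$.
\end{proof}

\section{K\"ahler differentials and cohomology in degree one}

To prove Theorem~\ref{main2} we forget the logarithmic structure and use $X$ as a flat lift of the singular scheme $Y$.

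\begin{notation}
Let $\Omega^\bullet_Y$ be the de Rham complex of K\"ahler differentials of $Y/k$, and put $\tau=\ker(\Omega^1_Y\to\omega^1_Y)$. Since $Y$ is reduced and $\omega^1_Y$ is locally free, $\tau$ consists of the sections of $\Omega^1_Y$ that vanish on the smooth locus.
\end{notation}

\begin{lemma}\label{torsion}
\leavevmode
\begin{enumerate}
\item The $\cO_Y$-module $\tau$ embeds in $\bigoplus_{i<j}\cO_{Y_i\cap Y_j}$.
\item The differential $d\colon\Omega^1_Y\to\Omega^2_Y$ is injective on $\tau$.
\item The Frobenius map $\cO_Y\to\cH^0(F_*\Omega^\bullet_Y)$ is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Work in a chart as in Remark~\ref{facts}. Let $M$ be the free $\cO_X$-module on $\dlog x_l$ for $l\le r$ and $dx_l$ for $l>r$. Let $M'\subset M$ be the span of all the $dx_l$, where $dx_l=x_l\dlog x_l$ for $l\le r$, and put $\varepsilon=\sum_{l\le r}\dlog x_l$. Then $\Omega^1_{X/W}(\log Y)=M/\cO_X\varepsilon$ and $\Omega^1_{X/W}=M'/\cO_Xp\varepsilon$. We have $M'\cap\cO_X\varepsilon=\cO_Xp\varepsilon$ and $M/M'=\bigoplus_{l\le r}\cO_X/x_l$. This gives an exact sequence
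\[
0\to\Omega^1_{X/W}\to\Omega^1_{X/W}(\log Y)\to\mathcal N\to0,\qquad \mathcal N=\Big(\bigoplus_i\cO_{Y_i}\Big)\Big/\cO_Y .
\]
The second map does not depend on the chart, since multiplying $x_l$ by a unit changes $\dlog x_l$ by a regular form. The middle term is $p$-torsion free and $\mathcal N$ is killed by $p$. Reducing modulo $p$, we find $\tau\simeq\mathcal N$, with the class of $\dlog x_l$ corresponding to the reduction of $p\dlog x_l\in\Omega^1_{X/W}$. Now apply Remark~\ref{facts}(4).

(2) By (1), it suffices to argue at the points lying on exactly two components. There $r=2$, and $\tau$ is generated by $x_2\,dx_1$, which is killed by $x_1$ and $x_2$. Modulo $(x_1,x_2)$, the sheaf $\Omega^1_Y$ is free on $dx_1,\dots,dx_{n+1}$, and $d(fx_2\,dx_1)\equiv f\,dx_2\wedge dx_1$. So if $fx_2\,dx_1$ is closed, then $f\in(x_1,x_2)$ and $fx_2\,dx_1=0$.

(3) The map is injective because $Y$ is reduced. If $df=0$, then the restriction of $f$ to each smooth variety $Y_i$ is a $p$-th power. The $p$-th roots agree on the reduced schemes $Y_i\cap Y_j$, so they glue by Remark~\ref{facts}(4).
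\end{proof}

The following is the Deligne--Illusie map in degree one, written out for a local complete intersection; compare \cite[\S3]{Bha12}.

\begin{construction}\label{psi}
Embed $X$ in a projective space $\bP$ over $W$. Let $I$ be the ideal of $X$, and let $\bar I=I/pI$ be the ideal of $Y$ in $\bP_k$. Since $Y$ is a reduced local complete intersection, the complex
\[
C_Y=\big[\bar I/\bar I^2\xrightarrow{\ d\ }\Omega^1_{\bP_k}|_Y\big],
\]
placed in degrees $0$ and $1$, is quasi-isomorphic to $\Omega^1_Y[-1]$.

Let $\varphi$ be the lift of Frobenius to $\bP$ that raises the homogeneous coordinates to the $p$-th power and acts on $W$ by the Witt vector Frobenius. For a function $f$ defined near a point of $\bP_k$, put $\lambda(f)=(\varphi(f)-f^p)/p$. If $f,f'\in I$ and $g\in\cO_\bP$, then
\[
\lambda(f+f')\equiv\lambda(f)+\lambda(f'),\qquad\lambda(gf)\equiv g^p\lambda(f)\pmod{(p,I)}.
\]
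Hence $\lambda$ induces an $\cO_Y$-linear map $\psi^0\colon\bar I/\bar I^2\to F_*\cO_Y$. The map $p^{-1}\varphi^*$ on $1$-forms induces an $\cO_Y$-linear map
\[
\psi^1\colon\Omega^1_{\bP_k}|_Y\to F_*\Omega^1_Y,\qquad g\,df\mapsto g^p\big(f^{p-1}df+d\lambda(f)\big),
\]
whose values are closed forms. For $f\in I$ we have $\psi^1(df)=d\psi^0(f)$. We thus obtain a map of complexes $\psi\colon C_Y\to F_*\Omega_Y^\bullet$.

On the smooth locus of $Y$, the induced map $\Omega^1_Y\to\cH^1(F_*\Omega^\bullet_Y)$ is the inverse Cartier isomorphism $df\mapsto[f^{p-1}df]$. Its kernel on $Y$ is therefore contained in $\tau$.
\end{construction}

\begin{proposition}\label{inequality}
For every line bundle $M$ on $Y$, we have
\[
\dim_kH^1\big(Y,(F_*\Omega^\bullet_Y)\otimes M\big)\ \ge\ h^1(M)+h^0(\Omega^1_Y\otimes M)-h^0(\tau\otimes M).
\]
\end{proposition}

\begin{proof}
Put $C=(F_*\Omega^\bullet_Y)\otimes M$. By Lemma~\ref{torsion}(3), the edge map $H^1(Y,C)\to H^0(Y,\cH^1(C))$ has kernel $H^1(Y,M)$. Construction~\ref{psi} gives a map $H^0(Y,\Omega^1_Y\otimes M)\to H^1(Y,C)$, and its composite with the edge map has kernel inside $H^0(Y,\tau\otimes M)$. So the image of the edge map has dimension at least $h^0(\Omega^1_Y\otimes M)-h^0(\tau\otimes M)$.
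\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
(1) The kernel of $H^1(Y,\Omega_Y^\bullet)\to H^1(Y,\cO_Y)$ is the image of the space of closed global sections of $\Omega^1_Y$. By Lemma~\ref{torsion}(2), that space has dimension at most $h^0(\Omega^1_Y)-h^0(\tau)$. Proposition~\ref{inequality} with $M=\cO_Y$ now shows that $H^1(Y,\Omega_Y^\bullet)\to H^1(Y,\cO_Y)$ is surjective. This map factors through $H^1(Y,\omega^\bullet_Y)$.

(2) Each nonempty $Y_i\cap Y_j$ is smooth and projective of pure dimension $n-1\ge1$. Hence $H^0(Y,\tau\otimes L^{-m})=0$ for all $m\geq1$, by Lemma~\ref{torsion}(1). Put
\[
u(m)=h^1(L^{-m})+h^0(\Omega^1_Y\otimes L^{-m}).
\]
The complex $(F_*\Omega^\bullet_Y)\otimes L^{-m}$ has terms $F_*(\Omega^j_Y\otimes L^{-pm})$, so its first hypercohomology group has dimension at most $u(pm)$. Proposition~\ref{inequality} gives $u(m)\le u(pm)$. On the other hand, $H^0(Y,\Omega^1_Y\otimes L^{-m})$ injects into $H^0(Y,\omega^1_Y\otimes L^{-m})$, so $u(m)=0$ for $m\gg0$ by Remark~\ref{facts}(3). Therefore $u(1)=0$.
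\end{proof}

\section{The graded Oort--Tate group scheme and its quotients}

We first recall the group scheme of \cite{TO70}, keeping track of its grading.

\begin{construction}[The group scheme]\label{OT}
Let $t\colon\bF_p\to\bZ_p$ be the Teichm\"uller map. There are constants $c_i\in\bZ_p$ such that
\begin{equation}\label{teich}
t(x+y)=t(x)+t(y)+p\sum_{i=1}^{p-1}c_i\,t(x)^it(y)^{p-i}\qquad(x,y\in\bF_p).
\end{equation}
Indeed, the functions $t(x)^it(y)^j$ with $0\le i,j\le p-1$ form a basis of the $\bZ_p$-valued functions on $\bF_p^2$. The function $(t(x+y)-t(x)-t(y))/p$ vanishes on both axes and is homogeneous of degree one under $\bF_p^\times$. So it only involves terms with $i,j\ge1$ and $i+j\equiv1\pmod{p-1}$, which forces $i+j=p$.

Put $A=W[a,b]/(ab-p)$ and $\cO(H)=A[z]/(z^p-az)$. Define
\[
\Delta(z)=z\otimes1+1\otimes z+b\sum_{i=1}^{p-1}c_i\,z^i\otimes z^{p-i},
\]
with counit $z\mapsto0$ and antipode $z\mapsto t(-1)z$. These formulas define a commutative group scheme $H$, finite and free of order $p$ over $A$. To see this, use the injection $A\to W[u^{\pm1}]$ with $a\mapsto u^{p-1}$ and $b\mapsto pu^{1-p}$. Since $\cO(H)$ is a free $A$-module, the required identities can be checked after this base change. There $\cO(H)$ becomes the ring of functions on $\bF_p$, with $z$ the function $x\mapsto u\,t(x)$. By \eqref{teich}, our formulas become those of the constant group $\bF_p$.

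All the structure maps are homogeneous for the weights
\[
\deg a=1-p,\qquad\deg b=p-1,\qquad\deg z=-1.
\]
The group $H$ is \'etale where $a\ne0$, and its fiber at $a=b=0$ is $\alpha_p$.
\end{construction}

\begin{construction}[A linear action]\label{action}
Fix an integer $N\ge2$. Let $S$ be the polynomial ring over $A$ in the variables $v$, $y_\alpha$, $y'_\alpha$ and $x_{\alpha,i}$, where $1\le\alpha\le N$ and $0\le i\le p-1$. We grade $S$ and $\cO(H)$ by $\bZ^2$ as follows.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$a$&$b$&$z$&$v$&$y_\alpha$&$y'_\alpha$&$x_{\alpha,i}$\\
\hline
$(1-p,0)$&$(p-1,0)$&$(-1,0)$&$(0,1)$&$(1,1)$&$(2,1)$&$(p-i,1)$\\
\hline
\end{tabular}
\end{center}
Let $T=\mathbb G_m^2$ be the torus acting through this grading. We let $H$ act on $\Spec S$ over $A$. It fixes $v$, $y_\alpha$ and $y'_\alpha$. For each $\alpha$, it acts on the $A$-span of $x_{\alpha,0},\dots,x_{\alpha,p-1}$ as on the regular representation, with $x_{\alpha,i}$ corresponding to $z^i$. The coaction $\rho\colon S\to S\otimes_A\cO(H)$ is homogeneous, so $R=S^H$ is a bigraded subring of $S$.

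Let $Z\subset\Spec S$ be the set of points with nontrivial stabilizer in $H$. It is closed, because the stabilizer scheme is finite over $\Spec S$. Put
\[
U=\Spec S\setminus\big(Z\cup\{a=v=0\}\cup\{y_1=\dots=y_N=0\}\cup\{y'_1=\dots=y'_N=0\}\big).
\]
This open set is stable under $H$ and $T$, and $H$ acts freely on it.
\end{construction}

\begin{lemma}\label{quotient}
\leavevmode
\begin{enumerate}
\item The set $Z$ has codimension at least $N$ in every fiber of $\Spec S\to\Spec A$.
\item The $W$-algebra $R$ is finitely generated, and $S$ is finite over $R$.
\item The image $V$ of $U$ in $\Spec R$ is open, $U\to V$ is an $H$-torsor, and $V$ is smooth over $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A geometric fiber of $H$ has prime order, so a nontrivial stabilizer is the whole group. The dual of the regular representation is faithful, so its fixed subspace has codimension at least one. There are $N$ copies of it.

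(2) and (3) We use the theorem on quotients by finite locally free group schemes \cite[Exp.~V, Th\'eor\`eme~4.1]{SGA3}. It says that $S$ is integral over $R$, that the fibers of $\Spec S\to\Spec R$ are the orbits, and that this map is a torsor over the image of the free locus. Then (2) follows from the Artin--Tate lemma. Finally, $U$ is smooth over $A$ and $U\to V$ is finite and faithfully flat, so $V$ is smooth over $A$ by \cite[17.7.7]{EGA}.
\end{proof}

\begin{construction}[The projective quotient]\label{proj}
Put
\[
Q=\Proj\bigoplus_{l\ge0}R_{(l,2l)}.
\]
This graded ring is finitely generated and $R_{(0,0)}=W$, so $Q$ is projective over $W$. Consider the invariant monomials
\[
f=y_\alpha y'_\beta v^4\qquad\text{and}\qquad f=(y_\alpha y'_\beta)^{p-1}a^2,
\]
of bidegrees $(3,6)$ and $(p-1,2p-2)$. Each defines an affine open $D_+(f)=\Spec (R_f)_{(0,0)}$ of $Q$. The bidegrees of the units $y_\alpha,y'_\beta\in R_f$ form a basis of $\bZ^2$, so
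\begin{equation}\label{chart}
\Spec R_f\simeq T\times D_+(f).
\end{equation}
The open sets $\Spec R_f$ cover $V$, and $V$ is $T$-stable. Hence $V$ is a Zariski locally trivial $T$-torsor over an open subscheme $Q^\circ\subset Q$.

Let $\cO(i,j)$ be the line bundle on $Q^\circ$ whose sections are the functions of bidegree $(i,j)$ on $V$. For sufficiently divisible $l>0$, the bundle $\cO(l,2l)$ is the restriction of a very ample line bundle on $Q$. Let $Q_1^\circ$, $Q^\circ_2$ and $Q^\circ_{12}$ be the zero schemes in $Q^\circ$ of $a$, of $b$, and of $(a,b)$.
\end{construction}

\begin{proposition}\label{ambient}
Put $m=(p+2)N$.
\begin{enumerate}
\item The scheme $Q^\circ$ is regular, and its special fiber is the divisor $Q_1^\circ+Q_2^\circ$. The $k$-schemes $Q^\circ_1$, $Q_2^\circ$ and $Q_{12}^\circ$ are smooth and irreducible, of dimensions $m$, $m$ and $m-1$.
\item The special fiber of $Q\setminus Q^\circ$ has dimension at most $m+2-N$.
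\item On $Q^\circ_1$ we have $\cO(1,2)\simeq\cO(1,0)$ and $\cO(Q^\circ_{12})\simeq\cO(p-1,0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The ring $A$ is regular, with $A/a=k[b]$, $A/b=k[a]$ and $A/(a,b)=k$. The scheme $V$ is smooth over $A$, of relative dimension $m+1$. Regularity, smoothness and the dimensions now follow from \eqref{chart}. Each of the three strata is the image of a nonempty open subset of an affine space, so it is irreducible.

(2) Let $\Sigma\subset\Spec S$ be the locus where some element of some $R_{(l,2l)}$, $l>0$, does not vanish. The natural map $\Sigma\to Q$ is surjective. Indeed, for such an element $g$, the ring $S_g$ is finite over $R_g$, and $(R_g)_{(0,0)}$ is a direct summand of $R_g$. So $Q\setminus Q^\circ$ lies in the image of $\Sigma\setminus U$.

Each of $b$, $y_\alpha$, $y'_\alpha$ and $x_{\alpha,i}$ has first degree at least as large as its second. Therefore every monomial of bidegree $(l,2l)$, $l>0$, is divisible by $a$ or by $v$, and $\Sigma$ does not meet $\{a=v=0\}$. The three other sets removed in the definition of $U$ have codimension at least $N$ in every fiber over $\Spec A$. Since $\Spec(S/p)$ has dimension $m+2$, the claim follows.

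(3) On $Q_1^\circ$ the section $v$ of $\cO(0,1)$ vanishes nowhere, and the section $b$ of $\cO(p-1,0)$ cuts out $Q_{12}^\circ$.
\end{proof}

\section{Non-closed forms and the failure of vanishing}

A torsor under a group scheme of height one gives rise to a differential form on its base. This is classical (see \cite{AM76,Eke87}); we spell it out in order to find the weight.

\begin{construction}[The form attached to the torsor]\label{form}
Let $U_1\to V_1$ be the restriction of $U\to V$ to $a=0$. These are smooth irreducible $k$-varieties, and we denote their function fields by $K'\supset K$, an extension of degree $p$. Modulo $a$ we have $z^p=0$, and we write
\[
\rho(g)\equiv g+\delta(g)z\pmod{z^2}\qquad(g\in S/a).
\]
Then $\delta$ is a derivation of bidegree $(1,0)$ which kills $\cO_{V_1}$. The torsor isomorphism $U_1\times H\simeq U_1\times_{V_1}U_1$ identifies $\Omega^1_{U_1/V_1}$ with $\cO_{U_1}dz$, by $dg\mapsto\delta(g)dz$. So near every point of $U_1$ there is a variable $g=x_{\alpha,i}$ for which $\delta(g)$ is a unit.

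Since $z^p=0$, every $p$-th power in $\cO_{U_1}$ is $H$-invariant. In particular $g^p$ and $\delta(g)^p$ are functions on $V_1$, and we can locally define a regular $1$-form on $V_1$ by
\[
s=\delta(g)^{-p}\,d(g^p).
\]
\end{construction}

\begin{proposition}\label{forms}
The local forms $s$ glue to a nonzero section of $\Omega^1_{Q^\circ_1}\otimes\cO(-p,0)$. Moreover, at least one of the two global $1$-forms
\[
\eta_\alpha=b\cdot\frac{y_\alpha}{v}\cdot s\in H^0\big(Q_1^\circ,\Omega^1_{Q_1^\circ}(-Q_{12}^\circ)\big),\qquad\alpha=1,2,
\]
is not closed.
\end{proposition}

\begin{proof}
Suppose that $\delta(g)\ne0$. Then $g\notin K$, so $K'=K(g)$ and $g^p\notin K^p$. Hence $d(g^p)\neq0$ in $\Omega^1_{K/k}$. Any other choice $g'$ can be written as $P(g)$, where $P$ is a polynomial with coefficients $q_i\in K$. Then $\delta(g')=P'(g)\delta(g)$, and in $\Omega^1_{K/k}$ we have
\[
d(g'^p)=d\Big(\sum_iq_i^p(g^p)^i\Big)=P'(g)^p\,d(g^p).
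\]
So $s$ does not depend on $g$, and it is a nonzero regular form on $V_1$.

If $g$ has bidegree $(e,1)$, then $g^p$ has bidegree $(pe,p)$ and $\delta(g)^p$ has bidegree $(pe+p,p)$. In a chart \eqref{chart} we can write $g^p=\mu^ph$, where $\mu$ is a Laurent monomial in the two torus coordinates and $h$ has bidegree $(0,0)$. Thus $s=\delta(g)^{-p}\mu^p\,dh$ is the product of a function of bidegree $(-p,0)$ and a form pulled back from $Q_1^\circ$. This proves the first claim. Since $by_\alpha/v$ has bidegree $(p,0)$, the $\eta_\alpha$ are $1$-forms on $Q_1^\circ$, and they are divisible by $b$.

Put $w=y_2/y_1$, so that $\eta_2=w\eta_1$. If both forms were closed, we would have $dw\wedge s=0$ in $\Omega^2_{K/k}$. But the pullback $\Omega^1_{K/k}\to\Omega^1_{K'/k}$ kills $s\neq0$ and does not kill $dw$. Hence $s$ and $dw$ are linearly independent over $K$, a contradiction.
\end{proof}

It remains to cut $Q$ down to relative dimension $n$ without losing these forms.

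\begin{lemma}\label{bertini}
Let $B\subset\bP^r_k$ be a smooth irreducible locally closed subvariety of dimension at least $3$, and let $\beta$ be a nonzero $2$-form on $B$. Then $\beta$ restricts to a nonzero form on $B\cap h$ for a general hyperplane $h$.
\end{lemma}

\begin{proof}
The variety of pairs $(x,h)$, with $h$ meeting $B$ transversally at $x$, is smooth over the dual projective space. Consider its open subset where $\beta_x$ is nonzero on $T_x(B\cap h)$. This subset is nonempty, because a nonzero alternating form on a vector space of dimension at least $3$ is nonzero on some hyperplane. Its image in the dual projective space is therefore open and nonempty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
Take $N=n+3$, and put $m=(p+2)N$ and $c=m-n$. By Proposition~\ref{ambient}(2), the special fiber of $Q\setminus Q^\circ$ has dimension at most $c-1$. Let $\eta$ be a non-closed form as in Proposition~\ref{forms}. Embed $Q$ in $\bP^r_W$ by a very ample line bundle restricting to $\cO(l,2l)$ on $Q^\circ$.

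Choose successively general hyperplanes $h_1,\dots,h_c$ in $\bP^r_k$, and let $\Lambda$ be their intersection. By the Bertini theorems \cite[Th\'eor\`eme~6.3]{Jou83} and Lemma~\ref{bertini}, we can arrange the following.
\begin{enumerate}
\item[(a)] The linear space $\Lambda$ does not meet $Q\setminus Q^\circ$.
\item[(b)] It meets $Q_1^\circ$, $Q_2^\circ$ and $Q_{12}^\circ$ transversally, and $Y_i=\Lambda\cap Q_i^\circ$ is irreducible for $i=1,2$.
\item[(c)] The restriction of $d\eta$ to $Y_1$ is nonzero.
\end{enumerate}
The closure of $Q_{12}^\circ$ has dimension $m-1\geq c$, so it meets $\Lambda$. By (a), the intersection $D=Y_1\cap Y_2=\Lambda\cap Q^\circ_{12}$ is nonempty.

Lift the hyperplanes to $W$, and let $X$ be their intersection with $Q$. Since $X$ is proper over $W$, (a) implies that $X\subset Q^\circ$. Let $x$ be a closed point of $X$. By (b), the equations of the hyperplanes, together with the local equations of those $Q_i^\circ$ that contain $x$, form part of a regular system of parameters of $\cO_{Q^\circ,x}$. As $p=ab$, it follows that $X$ is regular and flat over $W$, and that its special fiber is the simple normal crossings divisor $Y=Y_1+Y_2$. Thus $X$ is a semistable $W$-scheme of relative dimension $n$, and $Y$ is connected.

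The line bundle $L_0=\cO(1,2)|_X$ is ample. By Proposition~\ref{ambient}(3),
\[
\cO(-p,0)|_{Y_1}\simeq\cO_{Y_1}(-D)\otimes L_0^{-1}.
\]
By (c), the restriction of $\eta$ is a non-closed section of $\Omega^1_{Y_1}(-D)$. Since $\eta$ is a multiple of $s$, the restriction of $s$ is a nonzero section of $\Omega^1_{Y_1}(-D)\otimes L_0^{-1}$. Corollary~\ref{criterion} now gives the theorem.
\end{proof}

\begin{remark}
The proof of Theorem~\ref{main2} shows that $H^0(Y,\Omega^1_Y\otimes L^{-1})=0$ for all ample $L$ when $n\geq2$. So the twisted logarithmic form obtained from $s$ does not come from a global K\"ahler differential on $Y$, although its restriction to each component has no poles.
\end{remark}

The two corollaries follow by taking products and applying duality.

\begin{proof}[Proof of Corollary~\ref{cor1}]
Assume (3). For $i=0$, both (1) and (2) hold because $Y$ is reduced and projective of pure positive dimension. For $i=1$, they are the two parts of Theorem~\ref{main2}.

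Now assume that (3) fails. Let $C$ be a smooth projective curve of genus $2$ over $W$, and let $P$ be the line bundle defined by a section. The groups $H^1(C_k,P^{-1})$ and $H^0(C_k,\Omega^1\otimes P^{-1})$ are nonzero. Write $B_r=C^r$, with the ample line bundle $P_r=P^{\boxtimes r}$. By the K\"unneth formula,
\[
H^e(B_{r,k},\Omega^f\otimes P_r^{-1})\neq0\ \text{ if } e+f=r,\qquad H^e(B_{r,k},\Omega^f)\ne0\ \text{ if } 0\le e,f\le r .
\]
If $X$ is semistable, then so is $X\times_WB_r$. Its logarithmic de Rham complex is the external tensor product of $\omega_Y^\bullet$ and the de Rham complex of $B_{r,k}$, so the K\"unneth formula is compatible with $d_1$. Below, $(X,L)$ is taken from Theorem~\ref{main1}, and the product is polarized by $L\boxtimes P_r$.

Suppose that $j\ge1$. Take $r=i+j-1$, and take $X$ of relative dimension $n-r\geq2$. Multiply the two forms of Theorem~\ref{main1} by nonzero classes in $H^i(\Omega^{j-1}\otimes P_r^{-1})$ and in $H^i(\Omega^{j-1})$, respectively. The resulting classes on the product violate (1) and (2).

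Suppose that $j=0$ and $i\ge2$. To violate (1), take $r=i-2$ and $X$ of relative dimension $n-r\geq 3$, and use $H^2(Y,L^{-1})\otimes H^{r}(B_{r,k},P_r^{-1})$. To violate (2), take $r=n-2$ and $X$ of relative dimension $2$. Multiply a class in $H^2(Y,\cO_Y)$ with nonzero $d_1$, provided by Lemma~\ref{dual}, by a nonzero class in $H^{i-2}(B_{r,k},\cO)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Put $M=K_{X/W}\otimes L$. By Serre duality, $H^i(Y,M|_Y)$ is dual to $H^{n-i}(Y,L^{-1})$. If $n=2$, these groups vanish for $i>0$ by Theorem~\ref{main2}, and Nakayama's lemma gives $H^i(X,M)=0$ for $i>0$.

If $n=3$, the same argument gives $H^2(X,M)=0$. For the pair $(X,L)$ of Theorem~\ref{main1}, we then get
\[
H^1(X,M)/p\simeq H^1(Y,M|_Y)\simeq H^2(Y,L^{-1})^\vee\ne0.
\]
The module $H^1(X,M)$ is torsion, by Kodaira vanishing on the generic fiber. So its $p$-torsion submodule is nonzero, and that submodule is the cokernel of $H^0(X,M)\to H^0(Y,M|_Y)$.
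\end{proof}

\end{document}
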